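\documentclass[10pt,a4paper,twoside]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\kk}{\mathbf k}
\newcommand{\K}{\mathcal K}
\newcommand{\CC}{\mathcal C}
\newcommand{\LL}{\mathcal L}
\newcommand{\wM}{\widetilde M}
\newcommand{\wP}{\widetilde P}
\newcommand{\wU}{\widetilde U}
\newcommand{\wS}{\widetilde\Sigma}
\newcommand{\hN}{\widehat N}
\DeclareMathOperator{\MS}{SS}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\pr}{pr}

\newtheorem*{conj}{Conjecture}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}

\let\phi=\varphi
\let\e=\varepsilon

\begin{document}

\title{The Topology of Zollfrei $3$-Manifolds}
\author{Claude}
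\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every closed $3$-manifold with a Zollfrei Lorentzian metric is finitely covered by $S^2\times S^1$ or by a nontrivial circle bundle over a surface.
Together with the examples of Guillemin and Suhr this determines the Zollfrei $3$-manifolds up to finite covers. In particular they are all Seifert fibred, and
Guillemin's conjecture holds when the universal cover is causal.
\end{abstract}
\maketitle

\section{Introduction}

Following\footnote{53C22, 53C50, 57K33, closed geodesics, Lorentzian manifolds, contact topology} Guillemin \cite{guill}, a Lorentzian metric on a closed manifold is
{\it Zollfrei} if the orbits of its geodesic flow on the nonzero lightlike vectors are the fibres of a circle fibration. The same name is used for a manifold carrying
such a metric. In dimension three Guillemin's {\it standard examples} are compact quotients of the Einstein universe. Their underlying manifolds are the four closed
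manifolds covered by $S^2\times\R$ (see \cite{tollefson}), and he expected that no others occur.

\begin{conj}[\cite{guill}]
A Zollfrei $3$-manifold is diffeomorphic to one of the standard examples.
\end{conj}

Suhr \cite{suhr} disproved this by constructing Zollfrei metrics on all nontrivial orientable circle bundles over closed orientable surfaces. This reopened the problem
of deciding which $3$-manifolds are Zollfrei. His article ends with two test cases. The first, due to P.~Mounoud, is whether a Zollfrei $3$-manifold has to be Seifert
fibred. The second is whether all Seifert manifolds are Zollfrei, in particular the trivial circle bundles over surfaces of higher genus. The restrictions found in
\cite{suhr} need either a globally hyperbolic universal cover or a timelike Killing field.

We show, without any further assumption on the metric, that up to finite covers the manifolds of Guillemin and Suhr are the only ones.

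\begin{theorem}\label{T1}
Every closed connected Zollfrei $3$-manifold is finitely covered by $S^2\times S^1$ or by a nontrivial orientable circle bundle over a closed orientable surface.
\end{theorem}

With Suhr's theorem and geometrization (see \cite{afw,scott}) this gives a characterization.

\begin{cor}\label{C1}
A closed connected $3$-manifold has a finite cover which is Zollfrei if and only if it is a Seifert manifold modelled on $S^2\times\R$, $S^3$, $\mathrm{Nil}$ or
$\widetilde{\mathrm{SL}}_2(\R)$.
\end{cor}

So the answer to Mounoud's question is yes. For instance, no hyperbolic $3$-manifold is Zollfrei. The answer to the second question is no: an orientable circle bundle
over a closed orientable surface of positive genus is Zollfrei exactly if it is nontrivial. In section \ref{S3} we also deduce that the Conjecture holds if the
universal cover is causal, which was asked in \cite{guill}.

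The proof studies the contact $3$-manifold $N$ of lightlike geodesics. Contact isotopies of $N$ lift to the cosphere bundle of the spacetime, where they act on sheaves.
This restricts how the circle of light rays through a point can be moved in $N$. As a first consequence the lightlike geodesics have infinite order in the fundamental
group whenever that group is infinite, and this produces the Seifert fibration. To exclude Euler number zero we combine a second consequence with the classification of
tight contact structures on circle bundles and with holomorphic discs bounded by Lagrangian tori in the light cone.

\section{Proof}

Let $(M,g)$ be a closed connected Zollfrei $3$-manifold. Its finite covers are Zollfrei as well, so we assume that $M$ is oriented and time oriented. We freely use the
standard consequences of geometrization collected in \cite{afw}, such as the Poincar\'e conjecture and the residual finiteness of $\pi_1(M)$.

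\subsection{The Space of Lightlike Geodesics}

Let $\pi\colon S^*M\to M$ be the bundle of rays in $T^*M$, with the contact structure given by the canonical $1$-form $\lambda$. The covectors which are nonnegative on
all future pointing causal vectors form a bundle of closed discs $U\subseteq S^*M$. The metric identifies $P:=\partial U$ with the bundle of future pointing lightlike
directions. Denote by $\CC\subseteq T^*M\setminus 0$ the cone over $P$.

The characteristics of the hypersurface $\CC$ are the orbits of the geodesic flow. Since they are the fibres of a circle fibration, scaling acts freely and properly on
their orbit space. The quotient is a closed $3$-manifold $N$, and we get an oriented circle bundle
$$\rho\colon P\to N.$$
The form $\lambda|_\CC$ descends to the orbit space and identifies it with the symplectization of a cooriented contact structure $\xi$ on $N$. This construction is
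classical, see \cite{guill,low,msr}. We orient $N$ by $\xi$. The circle $P_p$ over $p\in M$ is mapped by $\rho$ to an immersed Legendrian curve, the {\it sky} of $p$.

Let $\gamma,s\in\pi_1(P)$ be the classes of the fibres of $\rho$ and of $\pi|_P$. We use the same letters for their images in other groups. Both classes are central, and
$$\pi_1(N)=\pi_1(P)/\langle\gamma\rangle,\qquad \pi_1(M)=\pi_1(P)/\langle s\rangle .$$
Over the universal cover $\wM$ we have $\wP=\partial\wU\subseteq S^*\wM$. The space $\hN$ of lightlike geodesics of $\wM$ is the covering of $N$ which belongs to the
subgroup $\langle s\rangle$. Its deck group is $\pi_1(M)/\langle\gamma\rangle$. We again write $\rho\colon\wP\to\hN$ for the projection.

\begin{lemma}\label{Ltight}
$(N,\xi)$ is tight. If $\pi_1(M)/\langle\gamma\rangle$ is residually finite, then $\hN$ is tight.
\end{lemma}

\begin{proof}
A contact form of $S^*M$ restricts on $P$ to a positive multiple of the pullback of a contact form of $N$. So the preimage under $\rho$ of an overtwisted disc is a
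plastikstufe with singular set $S^1$. By \cite[Theorem 1]{nied} a closed contact $5$-manifold containing a plastikstufe has no symplectic filling, whereas $S^*M$ is
filled by the disc cotangent bundle.

Under the second assumption an overtwisted disc in $\hN$ projects injectively to the quotient of $\hN$ by some subgroup of finite index of the deck group. That quotient
is the space of lightlike geodesics of a finite cover of $M$, hence tight.
\end{proof}

\begin{lemma}\label{Llift}
Every compactly supported contact isotopy of $\hN$ is induced by a contact isotopy of $S^*\wM$ preserving $\wP$ and $\wU$.
\end{lemma}

\begin{proof}
We work over $\wM/\langle\gamma\rangle$, where the projection to $\hN$ is proper. Regard the contact Hamiltonian as a homogeneous function on the symplectization of
$\hN$, pull it back to the light cone, and extend it to a homogeneous function with compact support in the cosphere bundle. The extension is constant along the
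characteristics of the light cone. Its flow therefore preserves the cone and induces the given isotopy. Now lift to $S^*\wM$.
\end{proof}

\begin{lemma}\label{LH}
There is a smooth function $H$ on $T^*\wM\setminus0$, homogeneous of degree one and with complete flow $\phi_t$, which vanishes on $\wP$, is positive on
$\wU\setminus\wP$ and negative outside $\wU$, and has the following property. For every compact $\Lambda\subseteq S^*\wM$,
\begin{equation}\label{E1}
\wP\cap\overline{\textstyle\bigcup_{t\in\R}\phi_t(\Lambda)}=\rho^{-1}(\rho(\Lambda\cap\wP)).
\end{equation}
\end{lemma}

\begin{proof}
Make $\rho\colon P\to N$ a principal circle bundle with connection form $\vartheta$, and let $\alpha$ be a contact form for $\xi$. Then $\rho^*\alpha+r\vartheta$ is a
contact form on $P\times(-\e,\e)$, where $r$ is the second coordinate. On $P\times\{0\}$ it induces the same hyperplane field as the contact structure of $S^*M$. By the
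neighbourhood theorem for hypersurfaces \cite[section 2.5]{geiges} it is a model for a neighbourhood of $P$ in $S^*M$. After possibly changing the signs of $r$ and
$\vartheta$ we have $U=\{r\ge0\}$ in this neighbourhood. The contact Hamiltonian $r$ generates the circle action. Shrink $\e$, extend $r$ to $S^*M$ without further
zeros, and let $H$ be the lift of the corresponding homogeneous function.

The flow $\phi_t$ preserves the collar of $\wP$, the coordinate $r$ and the projection of the collar to $\hN$. If $\eta_j\in\Lambda$ and
$\phi_{t_j}(\eta_j)\to\eta\in\wP$, then a subsequence of the $\eta_j$ thus converges to a point $\eta'\in\Lambda\cap\wP$ with $\rho(\eta')=\rho(\eta)$. The other
inclusion in \eqref{E1} is clear.
\end{proof}

\subsection{Sheaves on the Plane}

By a {\it sheaf} we mean a locally bounded complex of sheaves of vector spaces over $\kk:=\Z/2$. No finiteness of the stalks is assumed. Compactly supported cohomology
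commutes with increasing unions of open sets. We need the following properties of the microsupport $\MS$, see \cite[sections 5.3 and 5.4]{ks}.
\begin{itemize}
\item[(S1)] If $0$ is a regular value of a function $h$, then the nonzero covectors in $\MS(\kk_{\{h\ge0\}})$ and in $\MS(\kk_{\{h<0\}})$ are the positive multiples of
$dh$ along $\{h=0\}$. A sheaf is locally constant where its microsupport contains no nonzero covector.
\item[(S2)] If no nonzero covector of $\MS(F)$ is annihilated by $f^*$, then $\MS(f^{-1}F)\subseteq f^*\MS(F)$. If $\MS(F)$ and $-\MS(F')$ have no nonzero covector in
common, then $\MS(F\otimes F')\subseteq\MS(F)+\MS(F')$. If $f$ is proper on the support of $F$, then every covector of $\MS(Rf_*F)$ pulls back at some point to a
covector of $\MS(F)$.
\item[(S3)] If $\ell$ is proper and bounded below on the support of $F$, and $-d\ell\notin\MS(F)$ at all points of $\{\ell<c\}$, then $H^*_c(\{\ell<c\};F)=0$.
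\end{itemize}

Let $J$ be a compact interval and $G$ a sheaf near $J\times\R$ in the $(x,t)$-plane. Assume that for some constant $C$
\begin{equation}\label{E2}
|a|\le C|b|\quad\text{for all } a\,dx+b\,dt\in\MS(G)\text{ over }J\times\R .
\end{equation}
Call $x\in J$ a {\it negative event} if $\MS(G)$ contains a covector over $(x,0)$ with $b<0$, and a {\it positive event} if it contains one with $b>0$. Put
$$V(x):=H^*_c(\{x\}\times[0,\infty);G),\qquad V'(x):=H^*_c(\{x\}\times(0,\infty);G),$$
and let $d(x)$ be the total dimension of the cohomology of the stalk $G_{(x,0)}$.

\begin{lemma}\label{Lplane}
(1) If there is no negative event, then $H_c^*(I\times[0,\infty);G)=0$ for every half-open interval $I\subseteq J$, and $V(x)$ does not depend on $x\in J$. If there is no
positive event, the same holds for $(0,\infty)$ and $V'$.

(2) Suppose that the events are finitely many interior points of $J$ and that none is both positive and negative. Suppose further that $d$ is finite away from the events
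and changes its parity at each of them. If $V$ vanishes at both ends of $J$, then the number of negative events is even.
\end{lemma}

\begin{proof}
(1) Let $I=[x_0,x_1)$. Set $Q:=\{x\ge x_0,\ t\ge0\}$ in the first case and $Q:=\{x\ge x_0,\ t>0\}$ in the second. A covector $a'dx+b'dt\in\MS(\kk_Q)$ has $a'\ge0$, and
$b'=0$ unless $t=0$. Moreover $b'\ge0$ in the first case and $b'\le0$ in the second. By \eqref{E2} and the assumption on the events, (S2) applies to $G\otimes\kk_Q$ over
$J\times\R$. For $T>C(x_1-x_0)$ consider
$$\ell(x,t):=\frac{x-x_0}{x_1-x_0}+\frac tT .$$
Suppose $-d\ell\in\MS(G\otimes\kk_Q)$ at a point with $\ell<1$. Then $\MS(G)$ contains a covector with $a=-(x_1-x_0)^{-1}-a'$ and $b=-1/T-b'$. From \eqref{E2} we get
$|b|>1/T$. Hence $b'\ne0$ and $t=0$, and $b$ is negative in the first case and positive in the second. This was excluded.

By (S3) the compactly supported cohomology of $G$ on $Q\cap\{\ell<1\}$ vanishes. As $T\to\infty$ these relatively open triangles exhaust $Q\cap(I\times\R)$, which proves
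the vanishing for $I$. The intervals $(x_0,x_1]$ are treated by reflection. It follows that restriction from $[x_0,x_1]$ to either endpoint is an isomorphism.

(2) By (1), $V$ can change only at negative events, and $V'$ does not change there. The long exact sequence relating $V'(x)$, $V(x)$ and $G_{(x,0)}$ shows, passing
through $J$ from left to right, that away from the events $V$ and $V'$ have finite dimension and $\dim V\equiv\dim V'+d \pmod 2$. So the parity of $\dim V$ changes
precisely at the negative events.
\end{proof}

\subsection{Moving a Sky}

Assume in this section that $\wM$ is noncompact. Let $\Lambda\subseteq S^*\wM$ be a Legendrian sphere which is Legendrian isotopic to a fibre $S_p^*\wM$ and transverse to
$\wP$. Put
$$D:=\Lambda\cap\wU,\qquad S:=\partial D=\Lambda\cap\wP,\qquad L:=\rho^{-1}(\rho(S)).$$
By Lemma \ref{Llift}, the image of a sky under any compactly supported contact isotopy of $\hN$ occurs as $\rho(S)$, with $S$ a circle isotopic in $\wP$ to $\wP_p$.
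Further let
$$O:=\{(x,y)\in\R^2\mid x^2-1\le y<1-x^2\}.$$

\begin{prop}\label{Pkey}
(i) Let $f$ be an embedding of a neighbourhood of $\overline O$ into $\wM$. Suppose that every $\eta\in L$ over $f(\overline O)$ lies over the image of the interior of
$O$ and satisfies $\eta(\partial_yf)<0$. Then the intersection number of $\pi|_S$ with $f|_{\overline O}$ is even.

(ii) Let $f$ be a path in $\wM\setminus\pi(L)$, each of whose endpoints lies on a closed timelike curve disjoint from $\pi(\Lambda\cup L)$. Then the intersection number
of $f$ with $\pi|_D$ is even.
\end{prop}

The proof integrates the sheaf quantization of $\phi_t$ over a half line. This device comes from the projectors of Tamarkin \cite{tam} and Chiu \cite{chiu}. Part (i) is
in the spirit of the involutivity theorem of \cite{ks} and of Leverson's constraint on augmentations of Legendrian knots \cite{lev}.

\begin{proof}
The hypotheses and the intersection numbers are stable under small perturbations of $\Lambda$ and $f$. So we may assume that both are in general position.

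We use the quantization theorem of Guillermou, Kashiwara and Schapira \cite[Theorem 3.7]{gks}, see also \cite[section 2.1]{guillermou}. Applied to the skyscraper sheaf
$\kk_p$ and a contact isotopy taking $S^*_p\wM$ to $\Lambda$, it gives a compactly supported sheaf $F$ on $\wM$. Outside the zero section $\MS(F)$ is the cone over
$\Lambda$, and $F$ is simple along it. In particular, near a point where the front $\pi(\Lambda)$ is a single smooth sheet $\{h=0\}$ with conormal $dh$, the sheaf $F$
differs by an extension with a constant sheaf from a shift of $\kk_{\{h\ge0\}}$. Applied to $F$ and the flow of Lemma \ref{LH}, the theorem gives a sheaf $\K$ on
$\wM\times\R$ with $\K|_{t=0}=F$. All nonzero covectors in $\MS(\K)$ have the form
\begin{equation}\label{E3}
\eta-H(\eta)\,dt\quad\text{with }[\eta]\in\phi_t(\Lambda).
\end{equation}
Let $\Theta$ be the closure of $\bigcup_t\phi_t(\Lambda)$. By \eqref{E1} the zero set of $H$ on $\Theta$ is $L$.

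(i) Let $G$ be the direct image of $(f\times\mathrm{id})^{-1}\K\otimes\kk_{O\times\R}$ under $(x,y,t)\mapsto(x,t)$. It vanishes for $|x|\ge1$. By (S1) and (S2) every
nonzero $\zeta\in\MS(\kk_O)$ lies over $\partial O$ and has $\zeta(\partial_y)>0$. The hypothesis on $L$ ensures that (S2) applies to the pullback and to the tensor
product. So every covector $a\,dx+b\,dt\in\MS(G)$ satisfies
$$a\,dx=f^*\eta+\zeta,\qquad b=-H(\eta),$$
at some point of $\overline O$, where $\zeta\in\MS(\kk_O)$ and $\eta$ is zero or represents a point of $\Theta$.

The pairs $(\eta,\zeta)$ of this kind with $(f^*\eta+\zeta)(\partial_y)=0$ form a closed conic set over the compact set $\overline O$. On it $H(\eta)$ vanishes only for
$(\eta,\zeta)=0$. Indeed, $\eta=0$ forces $\zeta=0$, while $[\eta]\in L$ would give $\zeta=0$ and $\eta(\partial_yf)<0$. By compactness \eqref{E2} holds, say with
$J=[-2,2]$.

Consider the compact $1$-manifold
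$$A:=\{[\eta]\in\Lambda\mid \pi[\eta]\in f(\overline O),\ \eta(\partial_yf)\le0\}.$$
By \eqref{E3} every event is the $x$-coordinate of a point of $\partial A$. In general position these coordinates are pairwise distinct. The event can only be negative if
the point lies in $D$, and it can only be positive otherwise.

The cohomology of $G_{(x,0)}$ is the compactly supported cohomology of $f^{-1}F$ on the half-open vertical segment of $O$ over $x$. For generic $x$ this segment crosses
the front transversely, in finitely many points, each on a single smooth sheet. Cut it into small half-open pieces. Constant sheaves contribute nothing. By the local form
of $F$ a piece containing a crossing contributes dimension one if $\eta(\partial_yf)<0$, and nothing if $\eta(\partial_yf)>0$. Hence $d(x)$ is finite and congruent
modulo $2$ to the number of points of $A$ over $x$. This parity changes exactly at the $x$-coordinates of the points of $\partial A$. In particular all of these are
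events, and Lemma \ref{Lplane} shows that $\partial A\cap D$ has an even number of points.

The boundary of the compact $1$-manifold $A\cap D$ consists of $\partial A\cap D$ and of all points of $S$ over $f(\overline O)$. So the number of the latter is even too.

(ii) Put $G:=(f\times\mathrm{id})^{-1}\K$. Since $f$ avoids $\pi(L)$, the function $H$ has no zeros on the compact part of $\Theta$ over $f$. So (S2) and \eqref{E3} give
\eqref{E2}. The stalks of $F$ off the front have finite dimension, because $F$ vanishes outside a compact set and the dimension changes by one across each sheet. Thus
the events are the crossings of $f$ with $\pi(\Lambda)$, the parity of $d$ changes at each of them, and the negative ones are the crossings with $\pi(D)$. By Lemma
\ref{Lplane} it remains to prove
\begin{equation}\label{E4}
H^*_c(\{c(0)\}\times[0,\infty);\K)=0
\end{equation}
for every closed timelike curve $c\colon\R/\Z\to\wM\setminus\pi(\Lambda\cup L)$.

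A nonzero covector annihilating $\dot c$ lies outside $\wU$, so $H$ is negative on it. Hence the microsupport of $(c\times\mathrm{id})^{-1}\K$ contains no negative
multiple of $dt$. This stays true after tensoring with $\kk_{\{t\ge0\}}$ and with any local system on $\R/\Z$. We take the direct image with proper supports of $\kk_\R$
under $\R\to\R/\Z$. Then (S3) with $\ell=t$ yields
$$H^*_c(\R\times[0,\infty);G_c)=0,$$
where $G_c$ is the pullback of $(c\times\mathrm{id})^{-1}\K$ to $\R\times\R$. The sheaf $G_c$ satisfies \eqref{E2} and has no events. By Lemma \ref{Lplane}(1) and
exhaustion its compactly supported cohomology also vanishes on $(-\infty,0]\times[0,\infty)$ and on $[0,\infty)\times[0,\infty)$. The Mayer--Vietoris sequence of these
two closed sets gives \eqref{E4}.
\end{proof}

\subsection{The Seifert Fibration}

\begin{prop}\label{Pinf}
If $\pi_1(M)$ is infinite, then $\gamma$ has infinite order in $\pi_1(M)$.
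\end{prop}

\begin{proof}
Suppose not. By residual finiteness we can pass to a finite cover in which $\gamma$ is trivial. Then $\gamma\in\langle s\rangle$ in $\pi_1(P)$, the fibres of
$\wP\to\hN$ are circles, and $\hN$ is tight by Lemma \ref{Ltight}.

1) {\it $\hN$ is simply connected.} Its fundamental group $\langle s\rangle/\langle\gamma\rangle$ is a central subgroup of $\pi_1(N)$ with the infinite quotient
$\pi_1(M)$. Suppose it is nontrivial. Then $\pi_1(N)$ is neither a nontrivial free product nor cyclic, and it is infinite, so $N$ is aspherical. From $\pi_2(N)=0$ we get
$\gamma\ne1$ in $\pi_1(P)$. Thus $\langle s\rangle/\langle\gamma\rangle$ is finite, although $\pi_1(N)$ is torsion free.

2) {\it A sky can be contracted towards a point.} By the prime decomposition and geometrization, the universal cover $\hN$ of $N$ is a connected sum of copies of $S^3$,
$\R^3$ and $S^2\times\R$ along a tree. A sky therefore lies in the interior of a ball from which finitely many smaller balls have been removed. Drilling out arcs which
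join the inner boundary spheres to the outer one and miss the sky, we find an open set diffeomorphic to $\R^3$ containing the sky. Every tight contact structure on $\R^3$
is standard \cite{eli}. Cutting off the contact dilations of the standard $\R^3$, we can move the sky into an arbitrarily small ball around a fixed point $n_0\in\hN$.

3) {\it The contradiction.} Let $\Lambda$, $S$ and $L$ be obtained from such an isotopy by Lemma \ref{Llift}. Then $L$ lies in a thin tube around the circle
$\gamma_0:=\rho^{-1}(n_0)$, and $S$ is homotopic in this tube to $m\gamma_0$ for some $m\in\Z$. The bundle $P\to M$ is the unit circle bundle of a spacelike plane field
$E$, and $w_2(E)=w_2(TM)=0$. So some class in $H^1(P;\Z/2)$ is nonzero on $s$. As $S$ is homotopic to $\wP_p$, the number $m$ is odd.

A point of $\gamma_0$ is determined by the position and the tangent direction of the closed curve $\pi|_{\gamma_0}$. This curve thus has only finitely many multiple
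points. Choose an embedding $f$ of a neighbourhood of $\overline O$ which meets it exactly once, transversely, at $f(0)$. The covector $\eta_0\in\gamma_0$ over $f(0)$
annihilates the tangent of the curve, so $f^*\eta_0\neq0$, and we can arrange $\eta_0(\partial_yf)<0$. The choice of $f$ depends on $n_0$ only. For a sufficiently thin
tube the hypothesis of Proposition \ref{Pkey}(i) holds, and the intersection number of $\pi|_S$ with $f|_{\overline O}$ is $\pm m$. This is a contradiction.
\end{proof}

To use the second part of Proposition \ref{Pkey} we need closed timelike curves. They are provided by a standard argument from causality theory, compare \cite{ming}.

\begin{lemma}\label{Lctc}
If $\wM$ is diffeomorphic to $S^3$ or $\R^3$, then it contains a closed timelike curve.
\end{lemma}

\begin{proof}
Lift a future pointing timelike vector field from $M$ to $\wM$. A half orbit which stays in a compact set nearly returns to one of its limit points, and can then be closed
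up to a timelike loop. This settles the case of $S^3$.

Let $\wM\cong\R^3$ and assume that $p\notin I^+(p)$ for some $p$, where $I^+$ denotes the chronological future. After one period all future pointing lightlike geodesics
from a point $x$ meet in the point $\gamma\cdot x$. A lightlike segment longer than one period can thus be replaced by a broken one, so its endpoints are joined by a
timelike curve. Every point of $\partial I^+(p)\setminus\{p\}$ lies on a lightlike geodesic in the achronal set $\partial I^+(p)$ which starts at $p$ or is past
inextendible \cite[Theorem 8.1.6]{wald}. Consequently it is reached from $p$ within one period, and $\partial I^+(p)$ is compact. Since $\R^3$ has one end, $I^+(p)$ or
its complement is relatively compact. Both sets are nonempty. The first is invariant under the forward flow and the second under the backward flow, so we again find a
closed timelike curve.
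\end{proof}

\subsection{Trivial Bundles}\label{S2.5}

In this section and the next we suppose that $M=\Sigma\times S^1$, where $\Sigma$ is a closed oriented surface with Euler characteristic $\chi\le0$. We will reach a
contradiction.

The class $\gamma$ is central, and nontrivial by Proposition \ref{Pinf}. So it is a multiple of the class of the $S^1$-factor, for a suitable splitting if $M=T^3$. After
passing to a finite cover we may assume that it equals this class. Then $P\to M\to S^1$ has degree one on the fibres of $\rho$. Hence $\rho$ has a section
$\sigma\colon N\to P$ whose projection to $S^1$ is null-homotopic. At each point of $\sigma(N)$ take the tangent vector of the fibre of $\pi|_P$ and project it to $N$.
This defines a nowhere vanishing section $\tau$ of $\xi$, and hence a trivialization of $\xi$.

Let $Y$ be the restriction of the bundle $P\to M$ to $\Sigma\times\{1\}$. Then $\pi_1(P)=\pi_1(Y)\times\langle\gamma\rangle$, so $\rho|_Y$ induces an isomorphism
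$\pi_1(Y)\to\pi_1(N)$. It follows that $N$ is aspherical, and by Waldhausen's theorem \cite{waldhausen} $\rho|_Y$ is homotopic to a diffeomorphism. In this way $N$
becomes an oriented circle bundle
$$q\colon N\to\Sigma$$
with fibre class $s$, and $\hN$ is its pullback to the universal cover $\wS$. It is tight by Lemma \ref{Ltight}. The maps $q\circ\rho$ and $\pr_\Sigma\circ\pi$ from $P$ to
$\Sigma$ agree on $\pi_1(P)$ and are therefore homotopic. Fix a metric on $\Sigma$ and a number $C_0$ larger than the lengths of all tracks of such a homotopy. The homotopy
lifts to every covering of $\Sigma$.

Let $e$ be the Euler number of $N$, that is, the self-intersection number of the zero section of the disc bundle $Z$ with oriented boundary $N$. The trivialization $\tau$
and a Reeb field give a framing of $N$. For a compact oriented $4$-manifold $X$ with $\partial X=N$ let $p_1(X,\tau)$ be the Pontryagin number relative to this framing. By
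the signature theorem $p_1(X,\tau)-3\sign(X)$ does not depend on $X$.

\begin{lemma}\label{Lp1}
$p_1(Z,\tau)=2e$.
\end{lemma}

\begin{proof}
The flag
$$\ker d\rho\ \subset\ \ker d\rho\oplus\ker d\pi\ \subset\ d\rho^{-1}(\xi)\ \subset\ TP$$
(the Engel flag of $P$, see \cite{msr}) has oriented quotients, so it determines a framing of $P$ up to homotopy. Along $\sigma(N)$ this is the stabilization of the
framing above. The infinite cyclic cover of $P$ defined by $P\to S^1$ is diffeomorphic both to $Y\times\R$ and to $N\times\R$. In it $Y$ and a distant lift of $\sigma(N)$
bound a framed cobordism $W$. The intersection form of $W$ vanishes since $W\subseteq Y\times\R$. Gluing $W$ to the disc bundle bounded by $Y$ therefore changes neither
the signature nor the relative Pontryagin number. So we may compute on that disc bundle, which is a copy of $Z$, with the stable framing that $P$ induces on $Y$.

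Write $TM=\R X_0\oplus E$ with $X_0$ a future pointing unit timelike field and $E=X_0^\perp$, and let $i$ be the rotation of $E$ by a right angle. Identify the unit circle
bundle of $E$ with $P$ by $v\mapsto X_0+v$. The stable tangent bundle of the disc bundle of $E|_\Sigma$ is the pullback of $E\oplus TM=E\oplus E\oplus\R$. At $v\in Y$ the
outward normal and $\ker d\pi$ give the frame $(v,iv)$ of the first summand. The image of the flag in $TM$ is spanned successively by $X_0+v$, $iv$ and $X_0$. Up to
homotopy and a constant change of frame, both copies of $E$ are thus framed by $(v,iv)$. Each contributes the square of its relative Euler class to $p_1$. This Euler
class is the Thom class, whose square evaluates to $e$.
\end{proof}

A torus $T$ in a contact $3$-manifold is {\it pre-Lagrangian} if some contact form $\alpha$ restricts to a closed form on $T$. In that case $T$ is transverse to the contact
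planes.

\begin{lemma}\label{Lmaslov}
Let $B$ be an open annulus in a covering of $\Sigma$, and let $N_B$ be the pullback of $N$ to $B$. Let $T\subseteq N_B$ be a pre-Lagrangian torus whose inclusion is a
homotopy equivalence, and suppose that $B$ contains the $C_0$-neighbourhood of $q(T)$. Then $\int_s\alpha\neq0$ for the fibre class $s\in\pi_1(T)$. If $s$ is oriented
such that $\int_s\alpha>0$, then the Maslov index $\mu$ of the lines $TT\cap\xi$ along $s$, relative to $\tau$, is $0$ or $2$.
\end{lemma}

\begin{proof}
The form $\alpha$ lifts $T$ to a Lagrangian torus in the symplectization. Its preimage in the light cone is a Lagrangian torus $\LL\cong\rho^{-1}(T)\cong T\times S^1$. By the
choice of $C_0$,
$$\LL\subseteq T^*(B\times S^1)\cong T^*T^2\times\C ,$$
and the kernel of $\pi_1(\LL)\to\pi_1(B\times S^1)$ is generated by $\sigma(s)$. So $\pi_2(T^*(B\times S^1),\LL)$ is infinite cyclic, generated by a class $\beta$ with
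boundary $\sigma(s)$ and area $\int_s\alpha$.

The Maslov index of $\beta$ is the index of $T\LL$ relative to the vertical Lagrangian distribution. The index of a loop of pairs of Lagrangians is unchanged by reduction
along a hyperplane which contains one of them and is transverse to the other. First reduce along $T\CC$, which contains $T\LL$ and is transverse to the vertical. This
leads to the tangent space of the symplectization, and along $\sigma(s)$ the vertical becomes the span of the Liouville field and $\tau$. Next reduce along the kernel of
the Liouville form, which contains this span and is transverse to the lift of $T$. The result is the pair $(TT\cap\xi,\R\tau)$ in $\xi$. So $\beta$ has Maslov index
$\mu$, which is even as $\LL$ is orientable.

Because of the factor $\C$ the torus $\LL$ is displaceable (compare \cite{ls}). It therefore bounds a nonconstant holomorphic disc for every tame almost complex structure
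which is standard at infinity \cite{chekanov}, and then also a somewhere injective one \cite{lazz}. Such a disc has positive area. Hence $\int_s\alpha\ne0$, and with the
stated orientation the disc represents $j\beta$ with $j>0$. For a generic almost complex structure the unparameterized somewhere injective discs in this class form a
manifold of dimension $\dim\LL-3+j\mu=j\mu$. Thus $\mu\ge0$. If $\mu>0$, then $\LL$ is monotone with minimal Maslov number $\mu$. A monotone Lagrangian torus in a
subcritical Stein manifold has minimal Maslov number $2$, see \cite[Theorem 1 and the remark after its proof]{buh}.
\end{proof}

\subsection{The Theorem of Giroux and Honda}

We use the classification of tight contact structures on circle bundles in the following form. Let $R\subseteq\Sigma$ be the complement of an open disc.

\begin{theorem}[\cite{giroux}, \cite{honda2}]\label{TGH}
Let $\xi$ be a positive cooriented tight contact structure on an oriented circle bundle $N$ with Euler number $e$ over a closed oriented surface $\Sigma$ with $\chi\le0$.
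After an isotopy one of the following holds.
\begin{itemize}
\item[(a)] $\xi$ is invariant under the circle action, and the multicurve $\Gamma\subseteq\Sigma$ over which the fibres are Legendrian is nonempty.
\item[(b)] $\xi$ is tangent to all fibres.
\item[(c)] $\delta:=-\chi-e$ is positive, and $N|_R$ is isomorphic to $S^*R$ as a contact manifold fibred over $R$. The two dividing curves on the boundary of the remaining
solid torus are homologous in it to $1+\delta$ fibres. Moreover $(N,\xi)$ bounds a Stein structure on $Z$ in which a fibre over $R$ bounds a Lagrangian disc generating
$H_2(Z,\partial Z)$.
\end{itemize}
\end{theorem}

In (c) the signs are such that $\delta=0$ would describe $S^*\Sigma$. Let us indicate how the three cases appear in the sources. Suppose some Legendrian curve isotopic to a
fibre has twisting number zero. Then a nonseparating vertical torus through it can be made convex with vertical dividing curves, and (a) follows from the classification
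on its complement, which is recalled in \cite[Th\'eor\`eme 4.18]{cgh}. Otherwise the maximal twisting number is $-n<0$, and $\xi$ can be made tangent to the fibres over
$R$. Then either $ne=-\chi$ and (b) holds, or $n=1$ and $\delta>0$. In the last case the solid torus carries $\delta+1$ tight structures \cite[Theorem 2.3]{honda1}. They
are obtained by attaching a Stein handle to the disc cotangent bundle of $R$ along the $\delta+1$ different $\delta$-fold stabilizations of $\partial R$, see
\cite{gompf}. The Lagrangian discs are the cotangent fibres of $R$.

\begin{prop}\label{Ptriv}
There is no time oriented Zollfrei metric on $\Sigma\times S^1$ if $\chi\le0$.
\end{prop}

\begin{proof}
We keep the notation of section \ref{S2.5}. By Lemma \ref{Ltight}, Theorem \ref{TGH} applies to $N$. We absorb the isotopy into the choice of $q$.

{\it Case (a).} Suppose that a component of $\Gamma$ is not contractible. Let $B$ be the corresponding annular covering of $\Sigma$, and $T$ the torus over the closed lift
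of that component. An invariant contact form vanishes on the fibres in $T$, so its restriction to $T$ is pulled back from a circle. Thus $T$ is pre-Lagrangian with
$\int_s\alpha=0$, contradicting Lemma \ref{Lmaslov}.

So all components are contractible. In a double cover of $\Sigma$ the preimage of $\Gamma$ is then disconnected, and its complement has a disc component. By
\cite[Proposition 4.1]{giroux} an invariant contact structure with these two properties is overtwisted. This contradicts the tightness given by Lemma \ref{Ltight} for the
corresponding double cover of $M$.

{\it Case (b).} Projecting the contact planes to $\Sigma$ defines a fibrewise covering $N\to S^*\Sigma$ of some degree $n\ge1$. Choose a diffeomorphism $\wS\cong\C$. Then
$$\hN\cong\C\times\R/2\pi n\Z,\qquad \xi=\ker\operatorname{Re}(e^{-i\theta}dz),\qquad q(z,\theta)=z .$$
For a real function $h(\theta)$ put $w:=(h+ih')e^{i\theta}$. Since $w'=i(h+h'')e^{i\theta}$, the maps $(z,\theta)\mapsto(z+uw(\theta),\theta)$, $u\in\R$, form a contact
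flow. For $h=1$ and for $h=\cos(\theta/n)$ the loop $w$ avoids $0$, with winding numbers $n$ and $n-1$ respectively. We choose the function with odd winding number.

By Lemma \ref{Lctc} there is a closed timelike curve $c$ in $\wM=\wS\times\R$. Let $(z_0,t_0)$ be a point of $c$, and let $\Delta\subseteq\wS$ be a compact disc containing
the projection of $c$. A sky has degree $\pm1$ in the variable $\theta$, because it represents $s$. For large $u$ the flow therefore moves it to a curve whose projection
avoids the $C_0$-neighbourhood of $\Delta$ and has odd winding number around $z_0$. Cut the flow off, and define $\Lambda$, $D$, $S$ and $L$ by Lemma \ref{Llift}. By the
choice of $C_0$, the set $\pi(L)$ is disjoint from $\Delta\times\R$, and the projection of $\pi(S)$ to $\wS$ has odd winding number around $z_0$.

For large $j$ the closed timelike curves $\gamma^{\pm j}\cdot c$ miss the compact set $\pi(\Lambda)$, and this set lies between the heights $t_0-j$ and $t_0+j$. The segment
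$\{z_0\}\times[t_0-j,t_0+j]$ then satisfies the hypothesis of Proposition \ref{Pkey}(ii). Up to sign its intersection number with $\pi|_D$ is the odd winding number just
found. This is a contradiction.

{\it Case (c).} Let $\nu\in\Z$ be the rotation number, relative to $\tau$, of a Legendrian fibre over $R$. We first show that $|\nu|\le1$.

Consider a compact disc $\Delta\subseteq\wS$ whose boundary lies over the interior of $R$, and let $j$ be the number of lifts of $\Sigma\setminus R$ it contains. The torus
in $\hN$ over $\partial\Delta$ is convex, is ruled by Legendrian fibres, and has two dividing curves parallel to the conormal lift of $\partial\Delta$. The complement of
the $j$ discs in $\Delta$ has Euler characteristic $1-j$. So this lift is homologous over $\Delta$ to $1-j+j(1+\delta)=1+j\delta$ fibres. On the torus it has the class
$$m+ks,\qquad k:=1+j\delta,$$
where $m$ is the meridian. Choose $\Delta$ to contain the ball of radius $2C_0$ around a point $z_0$, and then a larger disc $\Delta'$ with corresponding number $k'>k+1$.

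The layer over $\Delta'\setminus\operatorname{int}\Delta$ contains convex tori of all slopes in one of the two arcs between $m+ks$ and $m+k's$
\cite[Proposition 4.16]{honda1}. Since $\hN$ is tight, the slope $m$ does not occur. Hence the layer is minimally twisting, and it contains a basic slice which starts at
the torus over $\partial\Delta$ and has dividing classes $m+ks$ and $m+(k+1)s$. A basic slice is unique up to coorientation \cite[section 4.3]{honda1}. Ours is therefore
contactomorphic to the layer
$$\{k\le|z_2|^2/|z_1|^2\le k+1\}$$
in the standard $S^3\subseteq\C^2$, with its boundary perturbed to be convex, and $s$ corresponds to the $z_1$-circle. Composing with complex conjugation if necessary, we may
assume that the coorientations agree.

Trivialize the contact structure of $S^3$ by $\tau_0:=(-\bar z_2,\bar z_1)$. A Legendrian fibre over $\partial\Delta$ meets each dividing curve once, so it becomes an unknot
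in $S^3$ with Thurston--Bennequin invariant $-1$. By Bennequin's inequality its rotation number relative to $\tau_0$ is zero. Thus $\tau$ and $\tau_0$ differ by $\pm\nu$
turns along $s$. Now let $T$ be a torus $\{|z_1|=\mathrm{const}\}$ inside the slice. It is pre-Lagrangian, and $TT\cap\xi$ is spanned by $iz_1z_2\tau_0$. Along the
positively transverse $z_1$-circle these lines have Maslov index $2$ relative to $\tau_0$, and so $2\pm2\nu$ relative to $\tau$. Lemma \ref{Lmaslov} with
$B=\wS\setminus\{z_0\}$ gives $|\nu|\le1$.

Finally we compute $p_1(Z,\tau)$ with the Stein structure. The outward normal and $\tau$ trivialize the complex bundle $TZ$ along $N$. The relative class $c_1$ takes the
value $\pm\nu$ on the Lagrangian disc bounded by a fibre. It is thus $\pm\nu$ times the Thom class, and $c_1^2=\nu^2e$. The relative Chern number $c_2$ is the Euler
characteristic $\chi$ of $Z$. From $p_1=c_1^2-2c_2$ and Lemma \ref{Lp1} we obtain
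$$\nu^2e-2\chi=2e .$$
For $\nu=0$ this gives $e=-\chi$, and for $\nu=\pm1$ it gives $e=-2\chi\ge-\chi$. Both contradict $\delta>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
If $\pi_1(M)$ is finite, then $M$ is covered by $S^3$, the total space of the Hopf bundle. Otherwise $\pi_1(M)$ has an infinite cyclic central subgroup by Proposition
\ref{Pinf}. In particular $M$ is prime, so it is $S^2\times S^1$ or irreducible. In the second case $M$ is Seifert fibred by the Seifert fibre space theorem
\cite{cj,gabai}. Being aspherical, it is then finitely covered by an oriented circle bundle over a closed oriented surface with $\chi\le0$ \cite{scott}. By Proposition
\ref{Ptriv} this bundle is nontrivial.
\end{proof}

\section{The causal case}\label{S3}

Guillemin \cite{guill} asked whether his conjecture holds if the universal cover is causal. Suhr \cite{suhr} proved this for globally hyperbolic universal covers, using
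Low's theorem on refocussing spacetimes. It is in fact enough to exclude closed timelike curves.

\begin{theorem}\label{T2}
Let $(M,g)$ be a closed connected Zollfrei $3$-manifold whose universal cover contains no closed timelike curve. Then $M$ is diffeomorphic to $S^2\times S^1$,
$\R P^2\times S^1$, $\R P^3\sharp\R P^3$ or the nonorientable $2$-sphere bundle over $S^1$.
\end{theorem}

\begin{proof}
By Theorem \ref{T1} the universal cover is diffeomorphic to $S^3$, $\R^3$ or $S^2\times\R$. Lemma \ref{Lctc} excludes the first two. The closed manifolds covered by
$S^2\times\R$ are the four listed ones \cite{tollefson}.
\end{proof}

We close with two questions. Theorem \ref{T1} concerns the underlying manifolds only. Can every Zollfrei metric on a circle bundle be deformed through Zollfrei metrics, on
some finite cover, to a stationary one? Secondly, the proof of Proposition \ref{Pinf} depends on the uniqueness of the tight contact structure on $\R^3$. Do the lightlike
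geodesics of a Zollfrei Lorentzian manifold with infinite fundamental group have infinite order in higher dimensions as well?

\end{document}
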